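\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{{\rm O}}
\newcommand{\id}{{\rm id}}
\newcommand{\EL}{{\rm EL}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Kazhdan groups acting on Bochner spaces and a converse to Delorme's theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the almost transitive separable Banach spaces $E$ for which property (T) forces isometric actions on $L_q(E)$ to have bounded orbits. This happens exactly when $q\le 2$ and $E$ is isometric to a subspace of an $L_q$ space. In every other case some Kazhdan group acts with dense orbits, and it can be chosen to extend any given isometric action of a countable group.

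The dichotomy follows from a criterion valid for all separable Banach spaces. Its proof combines a duality argument with the construction of a group whose generators contain copies of the words they generate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A classical theorem of Delorme \cite{Del} says that every isometric action of a group with Kazhdan's property (T) on a Hilbert space has bounded orbits. Bader, Furman, Gelander and Monod \cite{BFGM} extended it to subspaces of $L_q$ with $q\le2$. What makes the extension possible is that the norm of these spaces satisfies
\begin{equation}\label{eq:neg}
\sum_{i,j}c_ic_j\|x_i-x_j\|^q\le0\qquad\text{whenever }\sum_ic_i=0,
\end{equation}
so that an action on them produces an action on a Hilbert space.

Since the conclusion makes sense in any Banach space, one would like to know whether \eqref{eq:neg} is the only reason for which it can hold. Some Kazhdan groups do have unbounded actions on $L_p$ for large $p$ \cite{Pan,BP}. On the other hand, each Kazhdan group has fixed points on $L_p$ for $p$ slightly above $2$ (Fisher and Margulis, see \cite{BFGM}), and higher rank lattices have fixed points on all uniformly convex spaces \cite{LS}. Among the works closest to ours, Olivier \cite{Oli} proved that property (T) gives a spectral gap on noncommutative $L_p$ spaces. Marrakchi and de la Salle \cite{MS} obtained fixed points on the Schatten classes $S_p$, $1<p<2$, where \eqref{eq:neg} fails, and recorded Mimura's question of whether this persists for all noncommutative $L_p$ spaces with $p<2$.

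A space may have few isometric actions simply because it has few isometries. The problem is therefore most meaningful for \emph{almost transitive} spaces, those whose linear isometries have dense orbits on the unit sphere. This is a wide class, as every separable Banach space embeds isometrically in a separable almost transitive one \cite{Lus}. We solve the problem for the Bochner spaces $L_q(E)$, $1\le q<\infty$, over such spaces. For separable $E\neq0$ we prove the following.
\begin{itemize}
\item[i)] If $E$ is almost transitive, then all isometric actions of Kazhdan groups on $L_q(E)$ have bounded orbits if and only if $E$ satisfies \eqref{eq:neg}, see Theorem \ref{thm:dich}.
\item[ii)] If such an $E$ violates \eqref{eq:neg}, then a Kazhdan group acts on $X=L_q(E)$ with dense orbits. Identifying $X$ with $X\oplus_qX$, the group can be required to contain any given countable group of isometries of the first summand.
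\item[iii)] For arbitrary $E$, the conclusion of ii) holds unless $\ell_\infty(E)$ carries a non-zero continuous $q$-homogeneous function of negative type which is invariant under coordinatewise linear isometries, see Theorem \ref{thm:gen}.
\end{itemize}
A few words on these statements. The criterion in i) is isometric, so one violation of \eqref{eq:neg}, however small, is enough. For $q=2$ it singles out Hilbert spaces among almost transitive ones, and thus turns Mazur's rotation problem (see \cite{CFR}) into a question about property (T). It also gives the exact range of exponents for the spaces $L_q(L_p)$, and a negative answer to Mimura's question as stated above. These consequences are collected in Section \ref{se:ex}.

As far as we know, ii) is new already for scalar $L_p$, $p>2$. Finitely generated groups with dense orbits on Hilbert space were constructed in \cite{CTV}, but such groups cannot have property (T).

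Both i) and ii) are deduced from iii), whose proof has two parts. In Section \ref{se:comp} we show that, in the absence of invariant forms, every sufficiently symmetric function of negative type is controlled by its values on very short vectors. The use of de Finetti's theorem in this step follows \cite{BDK}. In Section \ref{se:groups} we place copies of all the short vectors that we need inside one vector, and copies of all the linear isometries that we need inside one isometry. Coding countably many elements in finitely many generators is an old idea \cite{NN,Gal}. So are recovering an element from its infinite repetition by a commutator \cite{And} and deducing property (T) from bounded generation \cite{Sha}. The additional point here is that the list to be coded contains all the words in the generators that code it. We resolve this circularity with a height function attached to an action of one of the Kazhdan groups of Ershov and Jaikin-Zapirain \cite{EJ}; see \cite{CK} for a related use of these groups in embedding problems.

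Finally, we stress that outside the almost transitive class iii) is only a sufficient condition, and we make no claim about its necessity.

\section{Preliminaries}

\subsection{Functions of negative type}
We refer to \cite{BHV} for the material in this paragraph. A function $\psi:A\to[0,\infty)$ on a group is \emph{of negative type} if $\psi(1)=0$, $\psi(a^{-1})=\psi(a)$ and $\sum c_ic_j\psi(a_i^{-1}a_j)\le0$ for all finite families $a_i\in A$, $c_i\in\R$ with $\sum c_i=0$. In this case $\sqrt\psi$ is subadditive and $e^{-\psi}$ is positive definite. If $\chi$ is real and positive definite with $\chi(1)=1$, then $1-\chi$ is of negative type. So is $a\mapsto\|a\xi-\xi\|^2$, for any isometric action on a Hilbert space and any point $\xi$. By a \emph{Kazhdan group} we mean a countable discrete group with property (T).

\begin{theorem}[Delorme--Guichardet]\label{thm:DG}
For a countable group $G$ the following are equivalent: $G$ is Kazhdan; every function of negative type on $G$ is bounded; every isometric action of $G$ on a real Hilbert space has a bounded orbit; every such action has a fixed point.
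\end{theorem}

\begin{theorem}[\cite{BDK}]\label{thm:BDK}
Let $1\le q\le2$. The function $\|\cdot\|^q$ is of negative type on a Banach space $E$ if and only if $E$ is linearly isometric to a subspace of some $L_q(\mu)$.
\end{theorem}

For $q>2$ and $E\ne0$ the function $\|\cdot\|^q$ is never of negative type, because its square root is not subadditive.

Let $W$ be a countable abelian group and $W^{(\N)}$ the group of finitely supported sequences in $W$, where $\N=\{1,2,\dots\}$. The dual of $W^{(\N)}$ is the compact metrizable group $\widehat W^{\N}$. Bochner's theorem and de Finetti's theorem \cite{HS} on this space give:

\begin{theorem}\label{thm:dF}
Let $\varphi$ be a positive definite function on $W^{(\N)}$ with $\varphi(0)=1$, invariant under transpositions of coordinates. There is a probability measure $\nu$ on the set of positive definite functions $\chi$ on $W$ with $\chi(0)=1$ such that $\varphi(a_1,a_2,\dots)=\int\prod_j\chi(a_j)\,{\rm d}\nu(\chi)$.
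\end{theorem}

\subsection{Invariant forms}
Banach spaces are real and $q\in[1,\infty)$. Isometries of a space $Z$ are understood to be surjective, hence affine, and $\OO(Z)$ is the group of the linear ones. We write $L_q(E)$ for $L_q([0,\infty);E)$. This space is isometric to $L_q([0,1];E)$, and to the $\ell_q$-sum of finitely or countably many copies of itself.

\begin{definition}[$q$-forms]
A $q$-form on a Banach space $Z$ is a function $N$ of negative type on the additive group of $Z$ such that $N(ta)=|t|^qN(a)$ for $t\in\R$ and $N\le C\|\cdot\|^q$ for some $C$.
\end{definition}

Since $\sqrt N$ is subadditive, a $q$-form is continuous and its zero set is a closed linear subspace. The group $\OO(E)^\N$ acts coordinatewise on the space $\ell_\infty(E)$ of bounded sequences in $E$. Our general hypothesis will be:
\begin{equation}\label{eq:H}
\text{the only $\OO(E)^\N$-invariant $q$-form on $\ell_\infty(E)$ is }0.
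\end{equation}

\section{Compression of vectors}\label{se:comp}

In this section $E\neq0$ is a separable Banach space satisfying \eqref{eq:H}, and $Z:=\ell_\infty(E)$.

\subsection{A duality argument}
Call a pair $(W,Q)$ \emph{admissible} if $Q$ is a countable subgroup of $\OO(E)^\N$ containing $-\id$, and $W$ is a countable additive subgroup of $Z$ invariant under $Q$ and under multiplication by $r^{1/q}$ for all rational $r>0$. Let $\mathcal N(W,Q)$ be the set of $Q$-invariant functions $N:W\to[0,\infty]$ such that:
\begin{itemize}
\item[-] $N(0)=0$ and $N(r^{1/q}a)=rN(a)$ for rational $r>0$;
\item[-] $\sqrt N$ is subadditive and $N$ is of negative type on the subgroup $\{N<\infty\}$.
\end{itemize}
No continuity is required of these functions. Nevertheless \eqref{eq:H} constrains them:

\begin{lemma}\label{le:dual}
Let $e\in Z$ and $\eps>0$. There are an admissible pair $(W,Q)$ with $e\in W$ and $f_1,\dots,f_m\in W$ such that
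\[
\sum_j\|f_j\|^q<\eps\qquad\text{and}\qquad N(e)\le\sum_jN(f_j)\quad\forall N\in\mathcal N(W,Q).
\]
\end{lemma}
\begin{proof}
The set $\mathcal B$ of all functions $N:Z\to\R$ with $0\le N\le\frac2\eps\|\cdot\|^q$ is compact for pointwise convergence. Consider the homogeneous linear conditions
\begin{equation}\label{eq:cond}
N(ga)=N(a),\qquad N(r^{1/q}a)=rN(a),\qquad\sum_{i,j}c_ic_jN(a_i-a_j)\le0,
\end{equation}
for $a,a_i\in Z$, $g\in\OO(E)^\N$, rational $r>0$ and $\sum c_i=0$. An element of $\mathcal B$ satisfying all of them is of negative type, hence continuous, hence an invariant $q$-form, hence zero. By compactness there is a finite family $\mathcal L$ of conditions \eqref{eq:cond} having no solution $N\in\mathcal B$ with $N(e)\ge1$.

Let $T\subset Z$ consist of $e$ and of the finitely many vectors at which $\mathcal L$ evaluates $N$. The polyhedra
\[
A_1:=\{N\ge0:\ N\text{ satisfies }\mathcal L,\ N(e)\ge1\},\qquad A_2:=\{N:\ N\le\tfrac2\eps\|\cdot\|^q\}
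\]
of $\R^T$ are disjoint, since a common point extended by zero would lie in $\mathcal B$. We claim that there are $\lambda_a\ge0$, $a\in T$, with
\begin{equation}\label{eq:lambda}
\sum_a\lambda_a\|a\|^q\le\frac\eps2,\qquad N(e)\le\sum_a\lambda_aN(a)\quad\text{for all }N\in[0,\infty)^T\text{ satisfying }\mathcal L.
\end{equation}
If $A_1$ is empty, take $\lambda=0$. Otherwise, disjoint polyhedra can be strictly separated, so there is a linear functional $\lambda$ with $\sup_{A_2}\lambda<\inf_{A_1}\lambda$. Finiteness of the supremum forces $\lambda_a\ge0$, and then the supremum equals $\frac2\eps\sum\lambda_a\|a\|^q\ge0$. We normalize so that $\inf_{A_1}\lambda=1$, and \eqref{eq:lambda} follows by homogeneity.

Increase each $\lambda_a$ to a positive rational, keeping $\sum\lambda_a\|a\|^q<\eps$, and let the $f_j$ be the vectors $\lambda_a^{1/q}a$, $a\in T$. Choose $(W,Q)$ admissible and containing $T$ and the isometries occurring in $\mathcal L$. Let $N\in\mathcal N(W,Q)$. If $N$ is infinite somewhere on $T$, then $\sum N(f_j)=\infty$. If not, $N|_T$ satisfies $\mathcal L$ (for conditions of the third kind use the points $a_i-a_1\in T$), and \eqref{eq:lambda} applies.
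\end{proof}

We now show how the functions in $\mathcal N(W,Q)$ arise. By a \emph{move} we mean one of the following countably many maps of $W^{(\N)}$ to itself:
\begin{itemize}
\item[a)] exchanging two entries;
\item[b)] replacing the first entry $a$ by $ga$, for a given $g\in Q$;
\item[c)] replacing the first entry $a$ by $n$ entries equal to $n^{-1/q}a$, for a given $n\in\N$, and shifting the others to the right.
\end{itemize}

\begin{lemma}\label{le:rep}
Let $(W,Q)$ be admissible and let $\psi$ be a function of negative type on $W^{(\N)}$ invariant under all moves. There is a probability measure $\nu$ on $\mathcal N(W,Q)$ such that
\[
e^{-\psi(a_1,a_2,\dots)}=\int e^{-\sum_jN(a_j)}\,{\rm d}\nu(N).
\]
\end{lemma}
\begin{proof}
Apply Theorem \ref{thm:dF} to $\varphi:=e^{-\psi}$. Thanks to a), the operations b) and c) can be performed on any entry without changing $\varphi$. Hence for $a\in W$ and $g\in Q$ we have
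\[
\int|\chi(a)-\chi(ga)|^2\,{\rm d}\nu=\varphi(a,-a)-\varphi(a,-ga)-\varphi(ga,-a)+\varphi(ga,-ga)=0.
\]
As $W$ and $Q$ are countable, almost every $\chi$ is $Q$-invariant. It is then real, because $-\id\in Q$. In the same way, expanding the square and using c), we get $\int(\chi(a)-\chi(n^{-1/q}a)^n)^2\,{\rm d}\nu=0$. So almost every $\chi$ also satisfies
\[
\chi(a)=\chi(n^{-1/q}a)^n\qquad\forall a\in W,\ n\in\N.
\]
For such a $\chi$ the case $n=2$ gives $0\le\chi\le1$, and $N:=-\log\chi$ satisfies $N(r^{1/q}a)=rN(a)$ for rational $r>0$. The function $e^{-N/n}=\chi(n^{-1/q}\,\cdot)$ is positive definite, so $n(1-e^{-N/n})$ is of negative type and has subadditive square root. Letting $n\to\infty$ we obtain $N\in\mathcal N(W,Q)$.
\end{proof}

\subsection{Compressible spaces}
The next definition contains all that the construction of the groups will require.

\begin{definition}[Compressible space]\label{def:comp}
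A Banach space $X$ is compressible if there are a countable abelian group $D$, a countable set $\mathcal T$ of maps $D\to D$, a function $|\cdot|:D\to[0,\infty)$ and elements $v,v_1,v_2,\ldots\in D$ with $|v_k|\to0$ such that:
\begin{itemize}
\item[i)] every $\mathcal T$-invariant function $\psi$ of negative type on $D$ satisfies $\psi(v)\le\psi(v_k)$ for all $k$;
\item[ii)] for every $a$ in a dense set $X_0\subset X$ there are an additive map $\iota_a:D\to X$ and a map $\pi_a:\mathcal T\to\OO(X)$ with
\[
\iota_a(v)=a,\qquad\|\iota_a(d)\|\le|d|\,\|a\|,\qquad\iota_a(\tau d)=\pi_a(\tau)\iota_a(d)\qquad\forall d\in D,\ \tau\in\mathcal T.
\]
\end{itemize}
We always take $0\in X_0$, with $\iota_0=0$ and $\pi_0\equiv\id$.
\end{definition}

\begin{proposition}\label{prop:comp}
The space $X=L_q(E)$ is compressible.
\end{proposition}
\begin{proof}
Let $e=(e_i)\in Z$ be a sequence dense in the unit sphere of $E$. For each $k$, Lemma \ref{le:dual} with $\eps=1/k$ gives an admissible pair and a finite sequence $v_k=(f_1,\dots,f_m)$. Let $(W,Q)$ be an admissible pair containing all these pairs. Let $D:=W^{(\N)}$, let $\mathcal T$ be the set of moves, and put $v:=(e,0,0,\dots)$ and $|d|:=(\sum_j\|d_j\|^q)^{1/q}$.

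\noindent{\bf (i)} Elements of $\mathcal N(W,Q)$ can be restricted to each of the smaller pairs, so they satisfy all the inequalities given by Lemma \ref{le:dual}. Lemma \ref{le:rep} then yields $\exp(-\psi(v))\ge\exp(-\psi(v_k))$.

\noindent{\bf (ii)} Let $X_0$ consist of the functions of the form $a(s)=t(s)e_{\kappa(s)}$, where, for some $\ell>0$, the real function $t$ vanishes on $[\ell,\infty)$ and both $t$ and $\kappa$ are constant on each interval of a finite partition of $[0,\ell)$. This set is dense. Fix one such representation for each non-zero $a\in X_0$.

For $z=(z_i)\in Z$ put $a^z(s):=t(s)z_{\kappa(s)}$. This depends linearly on $z$, with $a^e=a$ and $\|a^z\|\le\|z\|\|a\|$. Let $\iota_a(d)$ be the function which on the $j$-th block $[(j-1)\ell,j\ell)$ is the translate of $a^{d_j}$. The first two requirements are clear.

A move a) is implemented by exchanging two blocks. A move b) with $g=(g_i)$ is implemented by applying $g_{\kappa(s)}$ at each point $s$ of the first block. For c), cut each interval $J$ of the partition into $n$ equal parts and map the $j$-th part affinely onto $J+(j-1)\ell$; also, translate $[\ell,\infty)$ onto $[n\ell,\infty)$. Transporting functions by this bijection and multiplying by $n^{-1/q}$ on $[0,n\ell)$ gives the required element of $\OO(X)$.
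\end{proof}

\section{Kazhdan groups of isometries}\label{se:groups}

\subsection{An auxiliary action}
For a unital ring $R$, let $\EL_3(R)$ be the group generated by the elementary $3\times3$ matrices. By \cite{EJ}, it is Kazhdan whenever $R$ is a finitely generated associative unital ring.

\begin{lemma}\label{le:base}
There is a Kazhdan group $\Gamma$ acting on a countably infinite set $I$, together with
\begin{itemize}
\item[-] a function $\delta:I\to\N\cup\{0\}$,
\item[-] a $\Gamma$-invariant family of subsets of $I$, called small, which contains the finite sets and is closed under finite unions,
\item[-] pairwise disjoint sets $S_{n,j}\subset I$, $n\in\N$, $j\in\Z$, whose union $S$ is small,
\end{itemize}
such that for every $n\in\N$ the following hold.
\begin{itemize}
\item[i)] Some $\theta_n\in\Gamma$ maps each $S_{n,j}$ onto $S_{n,j+1}$ preserving $\delta$, and fixes the sets $S_{m,j}$, $m\ne n$, pointwise.
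\item[ii)] For every small $B$ and finite $F\subset\Gamma$ there is $\gamma\in\Gamma$ with $\gamma B\subset S_{n,0}$ and $\delta(\gamma x)>\delta(\beta x)$ for all $x\in B$, $\beta\in F$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $M_0$ be the $\mathbb F_2$-vector space whose basis is the set of finite words in the alphabet $\Z$. Consider three operators on it: $s$ prefixes the letter $0$; $s^*$ deletes an initial $0$ and kills all other words; $\sigma$ adds $1$ to the first letter and fixes the empty word. The ring $A$ generated by $s,s^*,\sigma^{\pm1}$ contains, for every word $w$, the operator $s_w$ which prefixes $w$ and the operator $s_w^*$ which deletes an initial $w$ and kills all other words.

Put $M:=\bigoplus_\Z M_0$. Let $R\subset{\rm End}(M)$ be generated by $A$, acting diagonally, by the shift $t$ of the summands and its inverse, and by the projection $p$ onto the $0$-th summand. Let $\Gamma:=\EL_3(R)$ and $I:=M^3\setminus\{0\}$.

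The space $M^3$ is a direct sum of copies of $M_0$ indexed by $\{1,2,3\}\times\Z$, which we call slots. A subset of $I$ is small if it lies in the sum of finitely many slots, and $\delta(x)$ is the length of the longest word occurring in $x$. Each $\beta\in\Gamma$ moves the slots by a bounded amount and lengthens words by at most some $c_\beta$. So $\beta$ preserves smallness and $\delta(\beta x)\le\delta(x)+c_\beta$. Let $S_{n,j}$ be the set of non-zero vectors in the slot $o:=(1,0)$ all of whose words begin with the letters $n,j$.

\noindent{\bf (i)} The operator $r:=1+s_n(\sigma-1)s_n^*$ adds $1$ to the second letter of the words beginning with $n$ and fixes the other words. It is invertible in $A$. By Whitehead's lemma $\theta_n:={\rm diag}(r,r^{-1},1)$ belongs to $\Gamma$, and it has the stated properties.

\noindent{\bf (ii)} For distinct slots $\lambda=(i,k)$, $\mu=(j,l)$ and $a\in A$, the map which adds $ax_\mu$ to $x_\lambda$ belongs to $\Gamma$. Indeed, for $i\ne j$ it is the elementary matrix with entry $t^kpat^{-l}$, and for $i=j$ it is a commutator of two such matrices.

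Let $B$ lie in the sum of the slots $\mu_1,\dots,\mu_m$, and pick a slot $\lambda$ different from these and from $o$. Choose distinct words $w_1,\dots,w_m$ beginning with $n,0$, all of the same length $L>\max_{\beta\in F}c_\beta$. Define $\gamma$ by performing the following operations in order: add $\sum_is_{w_i}x_{\mu_i}$ to $x_\lambda$; subtract $s_{w_i}^*x_\lambda$ from $x_{\mu_i}$ for every $i$; add $x_\lambda$ to $x_o$; subtract $x_o$ from $x_\lambda$. For $x\in B$ the result is the vector $\sum_is_{w_i}x_{\mu_i}$ in the slot $o$. It lies in $S_{n,0}$, and $\delta(\gamma x)=\delta(x)+L$.
\end{proof}

\subsection{The construction}
We keep the notation of Lemma \ref{le:base} and let $\Gamma$ act on functions on $I$ by $(\gamma\cdot f)(x):=f(\gamma^{-1}x)$. The group $\ell_1(I;X)\rtimes(\OO(X)^I\rtimes\Gamma)$ acts isometrically on $\ell_q(I;X)$, the element $(w,k,\gamma)$ sending $f$ to $w+k(\gamma\cdot f)$.

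\begin{proposition}\label{prop:group}
Let $X$ be a compressible Banach space, and let $P\subset\OO(X)$ and $Y\subset X$ be countable subgroups. Then $\ell_1(I;X)\rtimes(\OO(X)^I\rtimes\Gamma)$ has a Kazhdan subgroup $G$ containing all finitely supported functions $I\to P$ and $I\to Y$.
\end{proposition}
\begin{proof}
We use the notation of Definition \ref{def:comp}. For $m\in\N$ fix a map $\alpha_m:X\to X_0$ with $\|a-\alpha_m(a)\|\le\|a\|/m$. The values $\id\in\OO(X)$ and $0\in X$ will be called trivial.

\noindent{\bf Rules.} Let $\Omega$ be the set of pairs $\omega=(h,u)$ of functions $h:I\to\OO(X)$ and $u:I\to X$ which are trivial outside $S$. A \emph{rule} $f$ assigns to each $\omega\in\Omega$ a function $f^\omega$ on $I$ in such a way that, for some small $B$ and finite $F\subset\Gamma$ independent of $\omega$,
\begin{equation}\label{eq:local}
f^\omega\text{ is trivial outside }B,\qquad f^\omega(x)\text{ is determined by $x$ and }\omega|_{Fx}.
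\end{equation}
Let $\mathcal K$ and $\mathcal V$ be the smallest families of $\OO(X)$-valued and $X$-valued rules, respectively, with the following properties.
\begin{itemize}
\item[1)] They contain $\omega\mapsto h$, $\omega\mapsto u$ and, as rules independent of $\omega$, the finitely supported functions with values in $P$ and $Y$.
\item[2)] They are $\Gamma$-invariant groups under the pointwise operations, and $kw\in\mathcal V$ for $k\in\mathcal K$, $w\in\mathcal V$.
\item[3)] If $w\in\mathcal V$, the rule equal to $-\id$ where $w\ne0$ and to $\id$ elsewhere is in $\mathcal K$.
\item[4)] If $w\in\mathcal V$, $m\in\N$, $d\in D$ and $\tau\in\mathcal T$, then the rules
\[
w_{m,d}(x):=\iota_{\alpha_m(w(x))}(d)\qquad\text{and}\qquad x\mapsto\pi_{\alpha_m(w(x))}(\tau)
\]
are in $\mathcal V$ and $\mathcal K$ respectively.
\end{itemize}
These countably many operations preserve \eqref{eq:local}, so $\mathcal K$ and $\mathcal V$ exist and are countable. We have the pointwise bounds
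\begin{equation}\label{eq:pw}
\|w_{m,d}(x)\|\le2|d|\,\|w(x)\|,\qquad\|w(x)-w_{m,v}(x)\|\le\|w(x)\|/m.
\end{equation}
By induction on the number of operations, each $w\in\mathcal V$ admits a finite constant $C(w)$, which we take minimal, with
\[
\|w^\omega\|_{\ell_1}\le C(w)(1+\|u\|_{\ell_1})\qquad\text{for all }\omega=(h,u)\in\Omega\text{ with }u\in\ell_1(I;X).
\]
Enumerate $\mathcal K$ as $(k_n)_{n\in\N}$ and enumerate $\mathcal V$ as well. If $w$ is the $i$-th element of $\mathcal V$, put
\begin{equation}\label{eq:z}
z_{2i-1}:=w-w_{m,v},\qquad z_{2i}:=w_{m,v_m}.
\end{equation}
By \eqref{eq:pw} and $|v_m|\to0$ we can choose $m=m(i)$ so large that $C(z_n)\le2^{-n}$ for all $n$.

\noindent{\bf Choice of the generators.} Take $B_n$ and $F_n$ for which \eqref{eq:local} holds for both $k_n$ and $z_n$, and let $\gamma_n$ be given by Lemma \ref{le:base} ii) for $n,B_n,F_n$. Define $\Psi:\Omega\to\Omega$ by $\Psi(\omega)=(h',u')$, where
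\begin{equation}\label{eq:Psi}
h'(\theta_n^j\gamma_nx):=k_n^\omega(x),\qquad u'(\gamma_nx):=\tfrac12z_n^\omega(x)\qquad\text{for }n\in\N,\ x\in B_n,\ j\ge0,
\end{equation}
and all other values are trivial. This is well defined because $\theta_n^j\gamma_nB_n\subset S_{n,j}$.

By \eqref{eq:local} and Lemma \ref{le:base}, the value of $\Psi(\omega)$ at a point $y$ depends only on the values of $\omega$ on $\{\delta<\delta(y)\}$. Let $\omega_i=(h_i,u_i)$ be the $i$-th iterate of $\Psi$ on the trivial pair. By induction, $\omega_i$ and $\omega_{i+1}$ agree on $\{\delta<i\}$. Thus the sequence is eventually constant at each point, and its limit $\omega=(h,u)$ satisfies $\Psi(\omega)=\omega$. Moreover $\|u_{i+1}\|_{\ell_1}\le\frac12(1+\|u_i\|_{\ell_1})$, so $\|u\|_{\ell_1}\le1$ by Fatou's lemma.

From now on all rules are evaluated at this $\omega$. The families $\mathcal K$ and $\mathcal V$ give countable groups $K\subset\OO(X)^I$ and $V\subset\ell_1(I;X)$. We put
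\[
H:=K\rtimes\Gamma,\qquad G:=V\rtimes H.
\]
By 1), $G$ contains the required functions. By Theorem \ref{thm:DG}, it remains to find a bounded orbit for an arbitrary isometric action of $G$ on a Hilbert space.

\noindent{\bf The linear part.} By \eqref{eq:Psi} and Lemma \ref{le:base} i), the function $\theta_n\cdot h$ coincides with $h$ outside $S_{n,0}$ and is trivial on $S_{n,0}$. Therefore $h\,(\theta_n\cdot h)^{-1}=\gamma_n\cdot k_n$, which in the group $H$ reads
\[
k_n=\gamma_n^{-1}\,h\,\theta_n\,h^{-1}\,\theta_n^{-1}\,\gamma_n.
\]
So $H=\Gamma h\Gamma h^{-1}\Gamma$. Since $\Gamma$ is Kazhdan it fixes a point $\xi$, and then every element of $H$ moves $\xi$ by at most $2\|h\xi-\xi\|$. The circumcentre $\eta$ of the bounded set $H\xi$ is fixed by $H$.

\noindent{\bf The translations.} The function $\psi(w):=\|w\eta-\eta\|^2$ is of negative type on $V$, and it is $H$-invariant because $H$ fixes $\eta$. As $G\eta=V\eta$, we need to bound $\psi$.

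By 2) and 3), $K$ contains the function $k$ equal to $-\id$ on $\gamma_n\{z_n\ne0\}$ and to $\id$ elsewhere. From \eqref{eq:Psi} we get $u-ku=\gamma_n\cdot z_n$, whence
\begin{equation}\label{eq:stored}
\sqrt{\psi(z_n)}\le2\sqrt{\psi(u)}\qquad\forall n\in\N.
\end{equation}
Now let $w\in V$ come from the $i$-th rule of $\mathcal V$, and let $m=m(i)$. The map $d\mapsto w_{m,d}$ is a homomorphism $D\to V$. By 4) and Definition \ref{def:comp} ii), $w_{m,\tau d}$ lies in the $K$-orbit of $w_{m,d}$ for every $\tau\in\mathcal T$. Hence $d\mapsto\psi(w_{m,d})$ is a $\mathcal T$-invariant function of negative type on $D$, and Definition \ref{def:comp} i) gives $\psi(w_{m,v})\le\psi(w_{m,v_m})=\psi(z_{2i})$. With \eqref{eq:z} and \eqref{eq:stored} we conclude that
\[
\sqrt{\psi(w)}\le\sqrt{\psi(z_{2i-1})}+\sqrt{\psi(w_{m,v})}\le4\sqrt{\psi(u)}.\qedhere
\]
\end{proof}

We can now put the two parts together.

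\begin{theorem}\label{thm:gen}
Let $q\in[1,\infty)$, let $E\ne0$ be a separable Banach space satisfying \eqref{eq:H}, and put $X:=L_q(E)$. For every countable group $\Lambda$ of isometries of $X$ there is a Kazhdan group of isometries of $X\oplus_qX$ which contains $\lambda\times\id$ for all $\lambda\in\Lambda$ and all of whose orbits are dense.

In particular, some Kazhdan group acts isometrically on $X$ with all orbits dense.
\end{theorem}
\begin{proof}
Let $P$ be the group of linear parts of $\Lambda$, and $Y$ a countable dense subgroup of $X$ containing the translation parts. By Proposition \ref{prop:comp} we can apply Proposition \ref{prop:group}. The image of the resulting group $G$ in the isometry group of $\ell_q(I;X)$ is Kazhdan. It contains a dense set of translations and, for a fixed $x_0\in I$, the copy of $\Lambda$ acting on the coordinate $x_0$ alone. Finally, $\ell_q(I\setminus\{x_0\};X)$ and $X\oplus_qX$ are both isometric to $X$.
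\end{proof}

Every Kazhdan group is a quotient of a torsion-free hyperbolic Kazhdan group \cite{Cor}. So in the last assertion the group may be taken hyperbolic, if the action is not required to be faithful.

\subsection{The case of $E$ almost transitive}
Here condition \eqref{eq:H} can be read off the norm of $E$.

\begin{lemma}\label{le:at}
If $E$ is almost transitive and $\|\cdot\|^q$ is not of negative type on $E$, then \eqref{eq:H} holds.
\end{lemma}
\begin{proof}
Let $N$ be an invariant $q$-form on $\ell_\infty(E)$. Its restriction to constant sequences is an $\OO(E)$-invariant $q$-form on $E$. By continuity and almost transitivity it equals $c\|\cdot\|^q$, and the assumption forces $c=0$.

Fix a unit vector $e\in E$. Every sequence $(a_n)$ of unit vectors is a uniform limit of sequences $(g_ne)$ with $g_n\in\OO(E)$, so it lies in the closed subspace $\{N=0\}$. A general element of $\ell_\infty(E)$ has the form $(t_na_n)$ with $(t_n)\in\ell_\infty$ and $\|a_n\|=1$. Since sequences of signs span a dense subspace of $\ell_\infty$, we get $N=0$.
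\end{proof}

\begin{theorem}\label{thm:dich}
Let $q\in[1,\infty)$ and let $E\ne0$ be a separable almost transitive Banach space. The following are equivalent:
\begin{itemize}
\item[i)] $q\le2$ and $E$ is linearly isometric to a subspace of some $L_q(\mu)$.
\item[ii)] Every isometric action of a Kazhdan group on $L_q(E)$ has bounded orbits.
\item[iii)] No isometric action of a Kazhdan group on $L_q(E)$ has a dense orbit.
\end{itemize}
When these fail, the full conclusion of Theorem \ref{thm:gen} holds.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:BDK} and the remark after it, i) means that $\|\cdot\|^q$ is of negative type on $E$.

\noindent$\mathbf{(i)\Rightarrow(ii)}$ This is the argument of \cite{BFGM}. By integration, \eqref{eq:neg} holds in $L_q(E)$. So for any isometric action the function $g\mapsto\|g(0)\|^q$ is of negative type, and it is bounded by Theorem \ref{thm:DG}.

\noindent$\mathbf{(ii)\Rightarrow(iii)}$ A dense orbit is unbounded.

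\noindent$\mathbf{(iii)\Rightarrow(i)}$ If i) fails, Lemma \ref{le:at} shows that Theorem \ref{thm:gen} applies. This contradicts iii) and also proves the final claim.
\end{proof}

\subsection{Some consequences}\label{se:ex}
The case $q=2$ of Theorem \ref{thm:dich} is the converse to Delorme's theorem referred to in the title.

\begin{corollary}
A separable almost transitive Banach space $E$ is isometric to a Hilbert space if and only if every isometric action of a Kazhdan group on $L_2(E)$ has bounded orbits.
\end{corollary}

\begin{corollary}\label{cor:mixed}
Let $p,q\in[1,\infty)$. If $q\le p\le2$, all isometric actions of Kazhdan groups on $L_q(L_p)$ have bounded orbits. In all other cases the conclusion of Theorem \ref{thm:gen} holds for $X=L_q(L_p)$. In particular it holds for $X=L_p$, $p>2$.
\end{corollary}
\begin{proof}
The space $L_p$ is almost transitive (see \cite{CFR}). For $q\le2$, it is classical that $L_p$ embeds isometrically in an $L_q$ space exactly when $q\le p\le2$.
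\end{proof}

This has a consequence for spaces with no symmetry at all.

\begin{corollary}
Let $Y$ be an infinite-dimensional Banach space. Suppose that Kazhdan groups have bounded orbits in all their isometric actions on spaces finitely representable in $\ell_2(Y)$. Then $Y$ has type $p$ for all $p<2$ and cotype $r$ for all $r>2$.
\end{corollary}
\begin{proof}
Otherwise, by the Maurey--Pisier theorem \cite{MP}, $\ell_p$ is finitely representable in $Y$ for some $p\in[1,\infty)\setminus\{2\}$. Then $L_2(L_p)$ is finitely representable in $\ell_2(Y)$, and Corollary \ref{cor:mixed} gives a contradiction.
\end{proof}

We end with Mimura's question, referring to \cite{PX} for noncommutative $L_p$ spaces.

\begin{corollary}
Let $\mathcal M$ be a factor of type ${\rm III}_1$ with separable predual and $p\in[1,\infty)\setminus\{2\}$. The conclusion of Theorem \ref{thm:gen} holds, with $q=p$, for $X=L_p(L_\infty[0,1]\mathbin{\bar\otimes}\mathcal M)$.
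\end{corollary}
\begin{proof}
We have $X=L_p(E)$ with $E:=L_p(\mathcal M)$. We first check that $E$ is almost transitive. Compressing by projections $e_n\ne1$ increasing to $1$, we see that the unit vectors $x$ whose left and right supports differ from $1$ are dense in the sphere. All non-zero projections of $\mathcal M$ are equivalent, so such an $x$ equals $u|x|$ with $u$ unitary, and $|x|^p$ is a normal state. By \cite{CS} the unitary conjugates of any normal state are norm dense among normal states, and by \cite{Kos} the map $h\mapsto h^{1/p}$ is continuous from $L_1(\mathcal M)_+$ to $L_p(\mathcal M)$. Hence the isometries $x\mapsto uxv$, with $u,v$ unitary, act almost transitively.

Since $\mathcal M\cong\mathcal M\mathbin{\bar\otimes}B(\ell_2)$, the space $E$ contains $S_p$, which for $p\ne2$ does not embed in any commutative $L_p$ space (see \cite{McC,PX}). Theorem \ref{thm:dich} applies.
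\end{proof}

\end{document}
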